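# Beating the factor 3 for maximum flow time on identical machines

Claude

*Autonomous unpublished manuscript*

**Abstract.** First-in-first-out has been the best known algorithm for maximum flow time on identical machines since 1998, with ratio 3 − 2/m. Bansal, Rohwedder and Svensson asked whether the factor 3 can be improved. We give a polynomial-time (2+ε)-approximation and a quasi-polynomial-time (1+ε)-approximation. For related machines we improve the ratio from 13.5 to 3+ε.

## 1. Introduction

There are n jobs and m machines, with m part of the input. Job j is released at time r_j and must run without interruption on one machine. Its *flow time* is its completion time minus r_j. We minimize the largest flow time and call the optimum OPT. The processing time p_ij on machine i is p_j for *identical* machines, p_j/s_i for *related* machines, and arbitrary for *unrelated* machines.

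To my knowledge, the best previous results are these.

- **Identical machines.** FIFO has ratio 3 − 2/m [BCM, M]. Bansal, Rohwedder and Svensson [BRS] write: "It is an intriguing question whether this can be improved on; to the best of our knowledge even a PTAS could exist."
- **Related machines.** The ratio is 13.5 [BC].
- **Unrelated machines.** The ratio is O(√log n) [BRS, A]. For constant m there is an approximation scheme, in which the exponent of n grows with m [M].

We answer the question of [BRS] affirmatively. Our algorithms are randomized. Their guarantees always hold, and their running times are in expectation.

**Theorem 1.** For every fixed ε > 0, maximum flow time on identical machines has a polynomial-time (2+ε)-approximation.

**Theorem 2.** Suppose there are κ machine types, with m_τ machines of type τ, and p_ij depends only on j and the type of i. For 0 < ε ≤ 1/2, a (1+ε)-approximation can be found in time polynomial in the input size, 1/ε and

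$$\prod_\tau \binom{m_\tau+d_\tau}{m_\tau},\qquad d_\tau=O(\varepsilon^{-1}\log(m_\tau/\varepsilon)).$$

For identical machines the product is $m^{O(\varepsilon^{-1}\log(m/\varepsilon))}$. This is quasi-polynomial, and it is polynomial when $m\le 2^{\sqrt{\log n}}$. The estimate of OPT is deterministic, so the problem is not APX-hard unless NP ⊆ DTIME($n^{O(\log n)}$). For unrelated machines the product is $(1/\varepsilon)^{O(m)}$.

**Theorem 3.** For every fixed ε > 0, maximum flow time on related machines has a polynomial-time (3+ε)-approximation.

I do not obtain a polynomial-time approximation scheme for all m. That remains open.

**Approach.** The obstacle is that rounding errors accumulate over time. Liu and Reis [LR] keep every machine's accumulated error inside a fixed band by choosing which machine takes each job. Applied to all jobs, their theorem gives the factor 3 again. We use it to remove small jobs and to split pools of related machines.

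For large jobs we keep the same invariant by a new, randomized choice of machine. Each machine receives a small random offset once and carries it forever. The offsets hide the fine details of the state, so machines can exchange roles without creating further error.

Section 4 also uses the rounding idea of Bárány and Grinberg [BG], outlier removal as in [DV], and the principle that matching moments give close distributions (compare [DP, HN]).

## 2. Preliminaries

Given an assignment of jobs to machines, it is optimal to run each machine in release order. The resulting maximum flow time, the *value* of the assignment, is

$$\max_i\ \max_{a\le b}\ \Big(\sum_{j\text{ on }i,\ a\le r_j\le b}p_{ij}-(b-a)\Big).\tag{1}$$

This is standard; see [BRS]. With P = max_j min_i p_ij it gives P ≤ OPT ≤ nP, so we can guess OPT within a factor 1+ε. Rounding all data up to multiples of h changes (1) by at most (n+1)h. We keep at most n machines of each type, and we freely rescale ε by constants.

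**Chairman theorem [LR].** Given weights p_j > 0 and shares x_ij ≥ 0 with Σ_i x_ij = 1, one can find in polynomial time y_ij ∈ {0,1} with Σ_i y_ij = 1 and

$$\Big|\sum_{j\le t}p_j(x_{ij}-y_{ij})\Big|\le\max_j p_j\quad\text{for all } i,t.$$

Other notation is local to each section.

## 3. Proof of Theorem 2

Round the data to multiples of εP/(n+1), and make this the time unit. The optimum is now an integer between 1/ε and O(n²/ε). For each integer T in this range put W = 8⌈εT⌉. It suffices to either prove OPT > T or find an assignment of value at most T+4W.

### 3.1 Walks

Sort the jobs by release time. A *walk* is a sequence z⁰, …, z^N in ℤ^m, where N = n(m+1) and z⁰ is arbitrary. Step t chooses a machine i and an allowed amount s, and adds s·e_i − Δ_t·**1**. Each job j contributes m+1 steps:

- First comes a *job step*, with s = p_ij ≤ T and Δ_t = 0.
- Then come m *idle steps*, with s ∈ {0, …, T}. The last has Δ_t = min(r_{j+1} − r_j, T), where r_{n+1} = r_n. The others have Δ_t = 0.

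If OPT ≤ T, there is a walk in [0,T]^m. Track each machine's unfinished work, and use the idle steps to raise every coordinate to at least the amount about to be subtracted.

Conversely, the job steps of a walk in [−2W, T+2W]^m give an assignment of value at most T+4W. Indeed, each expression in (1) is at most a difference of two values of one coordinate.

Adding a fixed vector to a walk gives a walk. So does applying an element of Γ, the group of permutations of machines within types.

### 3.2 Generating noise from short labels

Let I be the set of integers in [−W, T+W]. Let L be the least power of two exceeding T+4W, so that L/W = O(1/ε).

**Lemma 4.** For every k ≥ 1 we can efficiently construct a distribution φ on the integers in [−W,W], a finite set of labels a with weights w(a), distributions A(z,·) on labels for z ∈ I, and distributions B(a,·) on integers, such that:

1. Σ_a A(z,a)B(a,x) = φ(x−z).
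2. O(ε⁻¹ log(k/ε)) labels have weight 1. The others have distinct integer weights in [2, 2L).
3. Σ_a A(z,a)√w(a) ≤ 1 + 1/k.

*Proof.* Let q = ⌈21 ln(64kL/W)⌉ and φ(u) ∝ (1 − u²/W²)^q. The terms with |u| ≤ W/8 contribute at least (W/4)(63/64)^q to the normalizing sum. Hence φ(W/4) ≤ (4/W)(20/21)^q.

We write φ(·−z) as a nonnegative combination of fixed distributions B(a,·). The coefficients define A(z,·). Let c be a multiple of W/2 nearest to z.

*The part |x−c| ≤ W/2.* Here the affine functions W ± (x−z) are nonnegative. Each is therefore a nonnegative combination of W/2+x−c and W/2−x+c. So this part is a nonnegative combination of the functions

$$(W/2+x-c)^l\,(W/2-x+c)^{2q-l},\qquad 0\le l\le 2q,$$

restricted to this interval. Normalize them and give them labels (c,l) of weight 1. There are O(qL/W) such labels.

*The remaining part ρ.* It vanishes for |x−z| ≤ W/4, and its total variation V is at most 4φ(W/4). Take the dyadic subdivision of {−2W, …, −2W+L−1}, and number its intervals level by level, starting with 1 at the root. Each non-root interval J is a label. Its weight is its number, B(J,·) is uniform on J, and

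$$A(z,J)=|J|\,\big(\min_J\rho-\min_{\mathrm{parent}(J)}\rho\big).$$

These terms telescope to ρ, because the minimum at the root is 0. Of two siblings of length ℓ, one has coefficient 0, and the other at most ℓ times the variation of ρ on their parent. So the intervals of length ℓ have total coefficient at most ℓV, and their weights are below 2L/ℓ. The dyadic labels thus contribute to item 3 at most

$$\sum_{\ell=1,2,4,\dots,L/2}\ell V\sqrt{2L/\ell}\ \le\ 4VL\ \le\ 64(L/W)(20/21)^q\ \le\ 1/k.\qquad∎$$

Apply the lemma to each type with k = m_τ. From now on A, B, φ and w denote products over all m coordinates, so item 1 holds for vectors.

The *signature* of a label vector is its Γ-orbit, that is, one multiset of labels for each type. Put η = 1/(6N) and Y = (3^κ/η)². Call a signature *light* if its weight is at most Y. By item 3 and Markov's inequality, a draw from A(z,·) is light with probability at least 1−η.

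The number of light signatures, even counting partial ones with fewer labels, is at most

$$2^\kappa Y^2\prod_\tau\binom{m_\tau+d_\tau}{m_\tau}.\tag{2}$$

The binomials count the choices of weight-1 labels. For the other labels, the sum of weight⁻² over all choices is at most $(\prod_{w\ge2}(1-w^{-2})^{-1})^\kappa=2^\kappa$, and each light choice contributes at least Y⁻². Every binomial is at least 2, so (2) is within the time bound of Theorem 2.

### 3.3 A linear program

Fix a representative of each light signature. An *action* at step t is a triple α = (a,i,s), where a is a representative and (i,s) is an allowed choice. Put v_α = s·e_i − Δ_t·**1**.

Draw u from B(a,·), and call u *good* if u and u+v_α both lie in I^m. Let In_α(g) be the probability that u is good and a draw from A(u,·) has signature g. Define Out_α(g) in the same way with A(u+v_α,·).

The program has nonnegative variables f_t(α), and o_t(g) for light g. Write In_t = Σ_α f_t(α) In_α and Out_t = Σ_α f_t(α) Out_α. The constraints are Σ_α f_t(α) ≤ 1 for all t and, for t < N,

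$$o_t(g)\le \mathrm{Out}_t(g),\qquad o_t(g)\le \mathrm{In}_{t+1}(g),\qquad \sum_g o_t(g)\ge1-3\eta .$$

For fixed α the coordinates are independent. A dynamic program over coordinates and partial signatures therefore computes all coefficients exactly. They are rationals of polynomial length.

**Lemma 5.** If OPT ≤ T, the program is feasible.

*Proof.* Take a walk z in [0,T]^m and a noise vector ξ ∼ φ. Let G_t be the law of the signature of a draw from A(z^t+ξ,·). It gives the light signatures mass at least 1−η.

To define f_t, draw a from A(z^{t−1},·). If a is light, permute it to its representative, and apply the same permutation to step t of the walk.

By item 1 of Lemma 4, the pair (u, u+v_α) is a permuted copy of (z^{t−1}+ξ, z^t+ξ), except that an event of probability at most η has been discarded. In particular u is good. So In_t ≤ G_{t−1} and Out_t ≤ G_t, each with total deficit at most η. Take o_t = min(Out_t, In_{t+1}). ∎

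**Lemma 6.** From a feasible solution we can sample, with probability at least 1/2, a walk in [−2W, T+2W]^m.

*Proof.* A *record* at step t is a tuple ω = (α,u,x,b,b′) with α = (a,i,s), u good and φ(x−u) > 0. Give it the mass

$$P_t(\omega)=f_t(\alpha)B(a,u)\,\frac{A(u,b)B(b,x)\cdot A(u+v_\alpha,b')B(b',x+v_\alpha)}{\varphi(x-u)}.$$

A record describes a legal step from x to x+v_α inside the required cube. Its *entry* is the Γ-orbit of (b,x), and its *exit* is the Γ-orbit of (b′, x+v_α).

By item 1, summing over b′ cancels the second factor of the numerator against the denominator. Summing over b does the same for the first factor. In particular P_t has total mass at most 1.

For an orbit O of pairs whose labels have signature g, let π(O) = Σ_{x:(b,x)∈O} B(b,x). This does not depend on the choice of b ∈ g, and these numbers sum to 1 for each g. The two cancellations give

$$P_t(\text{entry}=O)=\mathrm{In}_t(g)\,\pi(O),\qquad P_t(\text{exit}=O)=\mathrm{Out}_t(g)\,\pi(O).$$

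Draw ω_1 from P_1, failing with its missing mass, which is at most 3η. Suppose ω_t has exit O with signature g. Continue with probability o_t(g)/Out_t(g), taken to be 0 if g is not light. On continuing, draw ω_{t+1} from P_{t+1} conditioned on having entry O.

By induction Pr[ω_t = ω] ≤ P_t(ω), because the probability of continuing through O is at most o_t(g)π(O) ≤ P_{t+1}(entry = O). Hence we fail after step t with probability at most 1 − Σ_g o_t(g) ≤ 3η. The total failure probability is at most 3Nη = 1/2. On success, consecutive steps agree up to Γ, and undoing the permutations gives a walk.

The conditional draw is efficient. First sample (α,u,b), conditioned on b having signature g, by tracing back the dynamic program. Then obtain x by matching the coordinates of b uniformly at random to those of the previous exit with the same type and label. Finally sample b′ coordinate by coordinate. ∎

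Repeating the sampling until it succeeds proves Theorem 2.

## 4. Proof of Theorem 1

Fix a small ε with 1/ε an integer. By Theorem 2 we may assume that n is large and $2^{\sqrt{\log n}}\le m\le n$. Constants may depend on ε, and Õ hides powers of log n. Every fixed positive power of m thus dominates Õ(1). Put

$$q=\lceil\log n\rceil,\qquad \delta=\varepsilon/q^2,\qquad \beta=\delta/q^{20},\qquad h=\beta/n.$$

The *grid* is hℤ. Divide time into *cells* of length δ, and cells into *bins* of length β.

Let ⟨a,b⟩ = 1_{[a,∞)} − 1_{[b,∞)}, a signed interval. Write g ≡ g′ if ∫(g−g′)t^k dt = 0 for 0 ≤ k < q, and call g *null* if g ≡ 0. The *mass* of g is ∫|g|.

A *jump* moves at most 2q points z_i to points z′_i, all within an interval of length 6δ, so that Σ⟨z_i,z′_i⟩ ≡ 0. Equivalently, it preserves the first q power sums.

We will build a virtual schedule in which the times at which machines become free may jump. Gaussian offsets will then turn it into a real schedule.

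### 4.1 Tools

**Lemma 7.** Let z → z′ be a jump, and let ξ have independent N(0,σ²) coordinates, where σ = ε/q. The unordered multisets z+ξ and z′+ξ have total variation distance at most $(q!)^{-1/2}=n^{-\omega(1)}$.

*Proof.* Center the interval at 0 and scale so that σ = 1. Then ‖z‖², ‖z′‖² ≤ 18/q ≤ 1. The density of z+ξ relative to ξ has the Hermite expansion

$$e^{z\cdot x-\|z\|^2/2}=\sum_k H_k(z,x).$$

Here H_k is homogeneous of degree k in z. The terms are orthogonal in Gaussian L², with squared norms ‖z‖^{2k}/k!.

Average over all permutations of z. Then H_k becomes a symmetric polynomial of degree k in z, so it depends only on the first k power sums. The terms with k ≤ q therefore agree for z and z′. Each of the two tails has L² norm at most (q!)^{−1/2}. ∎

**Lemma 8.** Let ψ_j be smooth curves in a Euclidean space with Σψ_j(0)ψ_j(0)ᵀ ⪰ Id/4. Suppose ‖ψ′_j‖ ≤ K on [−ρ,ρ], where ρ ≤ 1/(4K). Then every y with ‖y‖ ≤ ρ/4 equals $\sum_j\int_0^{v_j}\psi_j$ for some v with ‖v‖₂ ≤ 4‖y‖.

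*Proof.* Write the sum as Mv + E(v), where M has columns ψ_j(0). The right inverse M⁺ has norm at most 2. On the ball of radius 4‖y‖, the derivative of E has norm at most K‖v‖₂ ≤ 1/4. So v ↦ M⁺(y − E(v)) maps the ball to itself and contracts by a factor 1/2. Take its fixed point. ∎

We also use Markov's polynomial inequality. A scalar or vector polynomial g of degree at most 2q satisfies max‖g′‖ ≤ 8q² max‖g‖/|J| on any interval J.

### 4.2 Removing small jobs

Scale so that OPT ≤ 1 ≤ (1+ε)OPT. Lay the jobs shorter than ε along a line in release order. Add a final small job so that the total length is a multiple of ε. Cut the line into *blocks* of length ε, and release each block with the first job it meets. Replace the small jobs by the blocks.

An assignment of the small jobs colors the line by machines. It thereby assigns each block fractionally. The chairman theorem rounds this to an assignment of blocks. On every prefix of the line, the two colorings give each machine the same length up to 2ε.

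The small jobs and the blocks released by any given time occupy prefixes whose lengths differ by at most ε. So (1) changes by at most 6ε. The same argument converts an assignment of blocks back into an assignment of small jobs.

Round all data up to the grid. Now all sizes lie in [ε,1] and OPT ≤ 1+8ε. Shorten to 3 every longer gap between consecutive releases. This preserves OPT, and undoing it cannot increase (1). So we may assume that releases lie in [3, H−12] for an integer H = O(n). It remains to find a schedule of value 2+O(ε).

### 4.3 A fractional schedule with starts everywhere

A *placement* of job j is a grid interval [t, t+p_j). The *load* at a time is the total weight of placements covering it. Solve the time-indexed linear program: each job spreads weight 1 over its placements inside [r_j, r_j+1+8ε], and the load is at most m. Then modify the solution twice.

1. Average it over all grid delays in [0,ε). If the unused capacity was ι(t), add a *dummy* placement [t, t+ε) of weight hι(t)/ε at every grid point t. The load is now exactly m everywhere. Hence the weight starting in (t−1,t] is at least m, and the weight starting in (t−ε,t] is at most m.
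2. Average everything over all grid delays in [0,1+ε). Now the weight starting at each grid point lies between hm/2 and hm/ε. The same weight ends there.

The second modification is the only place where we lose more than O(ε).

Keep the placements that start in [−ε,H). Those that start before 0 are dummies of total weight m. Regard them as m *initial jobs* of weight 1 each, whose ends we count but whose starts we do not. For 0 ≤ t < H,

$$m-\mathrm{load}(t)=\#\{\text{ends}\le t\}-\#\{\text{starts}\le t\},\tag{3}$$

with counts taken by weight.

### 4.4 Jobs that can carry errors forward

Delaying a job moves load from its start to its end. We want, in each cell, a family of jobs that can move any small error forward, exactly in its first q moments. Put

$$\psi(t,p)=\big(t^k,\ (t+p)^k\big)_{0\le k<q}\in\mathbb R^{2q}.$$

**Lemma 9.** For each cell c in [0,H) we can find a nonempty set P_c of sizes, lying in an interval of length δ, and a positive semidefinite matrix G_c, with the following properties. Call a placement a *carrier* of c if it starts in c and has its size in P_c.

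1. The weighted sum Ĝ_c of ψψᵀ over the carriers satisfies Ĝ_c ⪰ G_c.
2. For p ∈ P_c, the curve ψ(·,p) lies in the range of G_c. In the norm ‖y‖² = yᵀG_c⁺y, it satisfies ‖ψ(t,p)‖² ≤ 2/√m for all t ∈ c.

*Proof.* Let c = [a, a+δ). Before the last averaging, weight at least m started in (a−1,a]. That averaging spread each part of it uniformly over an interval containing c. Keep the heaviest of the 1/δ size classes of width δ. We obtain multiples ν(p) of h, with Σν(p) ≥ δm/3, such that size p has weight at least hν(p) at every grid point of c.

Start with all p for which ν(p) > 0, and let

$$G=\sum_p\ \sum_{t\in c\cap h\mathbb Z}h\,\nu(p)\,\psi(t,p)\psi(t,p)^{\mathsf T}.$$

Each curve lies in the range of G, because it is polynomial and does so at more than q points. In the norm given by G⁺,

$$\sum_p\sum_t h\,\nu(p)\,\|\psi(t,p)\|^2=\operatorname{rank}G\le 2q.$$

Delete every p for which ‖ψ(t,p)‖² > 1/√m somewhere in c. By Markov's polynomial inequality, such a p has Σ_t h‖ψ(t,p)‖² = Ω(δ/(q²√m)). So the deleted sizes have total ν-weight Õ(√m).

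If the new matrix G′ satisfies G′ ⪰ G/2, stop and take G_c = G′. Otherwise either the rank drops or the product of the nonzero eigenvalues at least halves, and we repeat.

The matrix h^{−2q}G has integer entries of size n^{O(q)}. The product of its nonzero eigenvalues therefore lies between 1 and n^{O(q²)}. So there are Õ(1) rounds. They delete weight Õ(√m) < δm/3, and some size survives. ∎

Fix one p_c ∈ P_c for each cell. Let Θ be the linear operator that translates the part of a function on cell c forward by p_c, and let R = Σ_{i≥0} Θ^i. A point that is repeatedly translated visits each cell at most once, since p_c > δ. Hence

$$\int_c|Re|\le\int|e|\qquad\text{for every function } e \text{ and cell } c.\tag{4}$$

### 4.5 Rounding

In this subsection all functions are restricted to [0,H).

**Lemma 10.** We can choose one placement for each job, including the initial jobs, and a set of dummy placements, so that:

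1. Each bin contains between βm/3 and 2βm/ε starts, and likewise ends. The numbers of starts and of ends before any bin boundary differ by Õ(1).
2. Ĝ_c ⪰ G_c/2 for every cell c.
3. For some function f of mass Õ(1) on each cell, load − m − f + Θf is null on each cell.

*Proof.* The weights always stay in [0,1], and each job keeps total weight 1. With d further linear equations, a vertex of this polytope has at most 2d fractional variables. Indeed, their number is at most d plus the number of fractional jobs, and each such job has at least two.

*First stage.* Group the jobs and dummy placements by the unit interval containing their earliest start. Each group spans O(1) time. In each group, move to a vertex while preserving the first q moments of the load on each cell, the start and end weights in each bin, and the matrices Ĝ_c. These are Õ(1) equations.

Now only Õ(1) variables per unit of time are fractional. Items 1 and 2 hold however we round them. For item 2, note that each carrier has ψψᵀ ⪯ (2/√m)G_c.

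*Second stage.* For k = 1, …, H−1, phase k changes only the fractional variables of jobs and dummies whose placements all end by time k. Let e_k be the resulting change in load, and put f_k = 1_{[0,k)}·Re_k.

The function e_k − f_k + Θf_k is supported in [k,k+1) and depends linearly on the changes. Require it to be null on each cell. These are q/δ equations, and making no change satisfies them. Move to a vertex. In a final phase H, round the remaining variables arbitrarily, and define e_H and f_H in the same way.

Then f = Σf_k has the required null property. On a cell in [k−1,k) we have f = R(Σ_{l≥k} e_l). Only placements that start before k and are still fractional after phase k−1 contribute. At most 2q/δ of these took part in phase k−1, and the others come from O(1) first-stage groups. Each has length at most 1 and changes in weight by at most 1. So (4) bounds the mass by Õ(1). ∎

### 4.6 Canceling the error

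Pair the k-th end with the k-th start, in time order. By item 1 of Lemma 10, partners before time H−1 lie in the same or adjacent bins. Since sizes are at least ε, the pairs link the placements into m *chains*, one for each initial job. The *gap* of a pair (e,s) is ⟨e,s⟩. By (3), the gaps sum to m − load away from the ends of the horizon.

For each cell c apply Lemma 8 to its chosen carriers [S_j, S_j+p_j). Use the norm of Lemma 9, the curves ψ(S_j+·, p_j), and the target

$$y=\int_c f(t)\,\psi(t,p_c)\,dt,\qquad \|y\|=\tilde O(m^{-1/4}).$$

By Markov's polynomial inequality on a slightly enlarged cell, we may take ρ = δ/(100q²) and K = 1. We get shifts with ‖v‖₂ = Õ(m^{−1/4}), and hence ‖v‖₁ = Õ(m^{1/4}), such that

$$\sum_j\langle S_j,\,S_j+v_j\rangle\equiv f1_c,\qquad \sum_j\langle S_j+p_j,\,S_j+p_j+v_j\rangle\equiv\Theta(f1_c).\tag{5}$$

Shift each carrier by v_j and keep the pairing. Every gap now has length at most 3β.

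The shifts subtract the first sum in (5) from the load and add the second. So by item 3 of Lemma 10, the new function m − load is a sum of null functions, each supported in an interval of length at most 3δ. Each cell gives one of mass O(βδm) from Lemma 10, and two of mass Õ(m^{1/4}) from (5).

Let the *window* J_i consist of the five cells centered on cell i. Assign each null function to the window whose middle cell contains the midpoint of its interval. On [1/2, H−2] we obtain

$$\sum\text{gaps}=\sum_i N_i,\qquad N_i\equiv0,\quad \operatorname{supp}N_i\subseteq J_i,\quad \int|N_i|=O(\beta\delta m).\tag{6}$$

### 4.7 Closing the gaps by jumps

We process the windows inside [1, H−4]. Their middle cells cover the starts of all actual jobs.

**Controls.** Give each such window D = ⌊δm/q⁷⌋ *teams*. Each team gets q *control pairs*, one with its start within δ/q⁵ of each of the q Chebyshev nodes of the window. All control pairs can be chosen distinct. Each such neighborhood contains at least δm/(2q⁵) starts, while the windows meeting it need at most 6qD pairs.

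Assign every other pair to the window whose middle cell contains its end, and spread these pairs evenly over the teams. Each team then has O(q⁷) pairs. Their gaps have total mass O(βq⁷) = O(δq⁻¹³).

Let s_1, …, s_q be a team's control starts. The team *holds* a function Q if its control machines are at positions s_k+v_k with Σ⟨s_k, s_k+v_k⟩ ≡ Q.

*A team can hold any Q supported in its window with mass O(δq⁻¹³), with its controls inside the window.* To see this, scale the window to [−1,1], and take as curve the vector of the first q Chebyshev polynomials. Its derivative has norm at most q³. At the nodes its Gram matrix is diag(q, q/2, …, q/2), so at the control starts the Gram matrix is at least Id. The nodes are Ω(q⁻²) from the endpoints, and the target has norm O(q⁻¹²). Apply Lemma 8 with K = q³ and ρ = q⁻⁴. When Q ≡ 0 it gives v = 0.

**Transfers between windows.** Let F_{i,g} be the sum of the gaps of team g in window i, and let F_i be the sum of all gaps assigned to window i. Let T_i be the restriction of Σ_{l≤i}(F_l − N_l) to J_i ∩ J_{i+1}. By (6),

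$$T_i-T_{i-1}=F_i-N_i\equiv F_i .$$

At most four terms contribute to T_i. So both T_i/D and F_i/D have mass O(δq⁻¹³).

**The virtual schedule.** There is one virtual machine for each chain. Its *position* is the time at which it becomes free. Process the windows from left to right. When window i is reached, a machine stands at the end e of each of its pairs (e,s).

1. Move each non-control machine from e to s, while subtracting ⟨e,s⟩ from what its team holds. Each move is a jump of q+1 machines. Afterwards team g holds −F_{i,g}.
2. For every two teams g and g′, add (F_{i,g} − F_{i,g′})/D to what g holds, and subtract it from what g′ holds. Each exchange is a jump of 2q machines. Afterwards every team holds −F_i/D.
3. Team g of window i−1 holds −T_{i−1}/D. Transfer this to team g of window i by one jump. The latter then holds −T_i/D.
4. The teams of window i−1 now hold 0, so all machines of that window stand at their starts. Run their jobs, which advances each position by the size of the job.

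All functions held along the way have mass O(δq⁻¹³), so every jump is possible. A job whose end belongs to window i has its start in a window of index at most i−2, because ε ≫ δ. It has therefore been run in time.

To begin, put each machine at the first pair of its chain that belongs to a processed window. In the first processed window, put the non-control machines at their starts and let every team hold −T_i/D. No actual job is skipped. The whole process uses poly(n) jumps.

### 4.8 The real schedule

Let z be the vector of virtual positions. The real machine playing role i first becomes free at x_i = z_i + ξ_i, with independent offsets ξ_i ∼ N(0,σ²) as in Lemma 7.

When virtual machine i runs a job, the real machine in that role runs it from time x_i. Both x_i and z_i increase by the job's size. Dummy jobs are idle time.

At a jump z → z′, no real free time changes. Instead we redistribute the roles among the machines involved. Choose the permutation π with probability proportional to

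$$\prod_i\exp\big(-(x_{\pi(i)}-z'_i)^2/2\sigma^2\big).$$

A dynamic program over subsets samples π in time 2^{O(q)} = poly(n).

This rule is the conditional law of the ordered vector z′+ξ given its multiset. So if x had the law of z+ξ before the jump, Lemma 7 shows that afterwards its law is within n^{−ω(1)} of that of z′+ξ. These errors add over the poly(n) jumps. Also Pr[|ξ_i| > ε] ≤ 2e^{−q²/2}. With probability 1−o(1), every job therefore starts within ε of its virtual start.

The real jobs never overlap on a machine, and job j runs inside [r_j − 2ε, r_j + 2 + 12ε]. Delaying everything by 2ε gives a feasible schedule of value 2+O(ε).

The fixed-point iterations of Lemma 8 converge geometrically. We can therefore compute positions and offsets to poly(n) bits, which changes the sampling probabilities negligibly. We check the resulting assignment exactly using (1), and repeat on failure. This proves Theorem 1. ∎

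## 5. Proof of Theorem 3

Scale the largest speed to 1, and guess T with OPT ≤ T ≤ (1+ε)OPT. Discard the machines slower than ε/n. In an optimal assignment their jobs have total size at most εT. Moving these jobs to the fastest machine leaves a value of at most (1+ε)T.

Let pool k consist of the remaining machines with speeds in ((1+ε)^{−k−1}, (1+ε)^{−k}], and let S_k be its total speed. Treat each nonempty pool as one unrelated machine. On it, job j takes time p_j/S_k if p_j ≤ T(1+ε)^{−k}, and is forbidden otherwise.

Averaging the inequalities from (1) over a pool, with weights s_i/S_k, shows that the new instance has optimum at most (1+ε)T. There are O(ε⁻¹ log(n/ε)) pools. So Theorem 2 finds an assignment to pools of value at most (1+ε)²T in polynomial time.

Within pool k, apply the chairman theorem in release order with shares s_i/S_k. Over any interval of release times, machine i receives its share of the pool's work plus at most

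$$2T(1+\varepsilon)^{-k}\le 2(1+\varepsilon)s_iT.$$

By (1), the value is at most (1+ε)²T + 2(1+ε)T = (3+O(ε))·OPT. ∎
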